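# Steklov isospectral deformations of convex domains, and surfaces of every genus with one spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite-dimensional torus of pairwise noncongruent, strictly convex, real-analytic plane domains with the same Steklov spectrum. We also show that two compact surfaces carry Steklov isospectral metrics if and only if they have the same number of boundary components and both or neither are disks. In particular, the spectrum does not bound the genus and does not detect orientability. Finally, isospectral families of flat surfaces are always compact in genus zero, and compactness fails on every other surface with at most two exceptions.

## 1. Introduction

A *surface* is compact, connected and smooth, has nonempty boundary, and need not be orientable. Given a metric, its Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ are the eigenvalues of the Dirichlet-to-Neumann operator $\Lambda$, counted with multiplicity. They depend only on the conformal class and the boundary length element. Each choice of these two data is represented by exactly one flat metric, found by solving a Dirichlet problem for the conformal factor.

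### Previous results

*Non-uniqueness.* Gordon, Herbrich and Webb [GHW] constructed isospectral flat surfaces. Hu, Shi and Tang [HST] found pairs of noncongruent isospectral convex plane domains, solving a problem posed in [GP, CGGS]. Both constructions use Sunada's method and give finite isospectral sets. To our knowledge, nontrivial continuous isospectral families were known only in higher dimensions. For convex polygons there are generic finiteness results [DGMRV].

*Topology.* Girouard, Parnovski, Polterovich and Sher [GPPS] proved that the spectrum determines the number and lengths of the boundary components. They asked whether it determines orientability, and whether it always distinguishes a Möbius band from a disk. The genus is invisible in the eigenvalue asymptotics [LS], but we know of no earlier example of isospectral surfaces that are not homeomorphic.

*Compactness.* A family of metrics is *compact* if every sequence in it has a subsequence that converges in $C^\infty$ to a metric, modulo diffeomorphisms. After work of Edward [E2], Jollivet and Sharafutdinov [JS2] proved that isospectral families of flat disks are compact. Jin and Wang proved this for flat annuli [JW1] and for all plane domains [JW2]. They also treated flat surfaces of genus zero, assuming a bound on the boundary length of the hyperbolic representative [JW2, Theorem 1.4].

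### New results

Let $\mathbb T$ be the unit circle and $\mathbb D$ the unit disk.

**Theorem A.** *Every $C^\infty$ neighborhood of the identity contains a family of conformal embeddings $F_\omega:\overline{\mathbb D}\to\mathbb C$, $\omega\in\mathbb T^{\mathbb N}$, such that the domains $F_\omega(\mathbb D)$*

1. *are strictly convex, with real-analytic boundary;*
2. *all have the same Steklov spectrum;*
3. *are pairwise noncongruent.*

*The map $\omega\mapsto F_\omega$ is continuous from the product topology to $C^\infty(\overline{\mathbb D})$, and $F_\omega(\zeta)$ is real-analytic in $\zeta$ and any finitely many coordinates of $\omega$.*

Thus convex analytic domains can be deformed isospectrally, and the compactness theorems above cannot be improved to finiteness. The picture resembles the isospectral tori of Hill's equation [MT].

**Theorem B.**

1. *For each $b\ge1$ there is a single sequence that is the Steklov spectrum of a flat metric on every surface with $b$ boundary components other than the disk.*
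2. *A surface that is Steklov isospectral to some metric on the disk is diffeomorphic to the disk.*

*Consequently, by [GPPS], two surfaces carry isospectral metrics if and only if they have the same number of boundary components and both or neither are disks.*

This answers both questions of [GPPS] mentioned above. Part 2 is proved using the determinant of $\Lambda$. For orientable surfaces with connected boundary that determinant was computed by Korikov and Kokotov [KK], and in part 2 we claim novelty only for nonorientable surfaces.

**Theorem C.**

1. *Every Steklov isospectral family of flat orientable surfaces of genus zero is compact.*
2. *Suppose that $\Sigma$ is not diffeomorphic to a plane domain, a Möbius band or a one-holed torus. Then $\Sigma$ carries an isospectral sequence of flat metrics with no subsequence converging to a metric, even in $C^0$, modulo diffeomorphisms.*

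Part 1 removes the hypothesis of [JW2, Theorem 1.4]. We leave the Möbius band and the one-holed torus open.

### Method

Let $r^nv_n$, with $r$ small, be the Fourier coefficients of the map from arc length to a conformal boundary coordinate. The eigenvalues come in close pairs. When $b=1$, we show that the midpoint of the $k$-th pair measures $|v_{k+1}|$, while its splitting measures the modulus of a Grunsky coefficient $B_{kk}=v_{2k}+\cdots$. The phases of the odd coefficients remain free.

The errors are uniform in $k$, so all the equations can be solved at once in $\ell^\infty$. The same argument absorbs the effect of any topology placed behind long collars. Grunsky coefficients also appear in work on the inverse Neumann–Poincaré problem [AC].

We use the following standard facts ([E1], [GPPS], [JW2, §2]). Let $D=-i\,d/ds$, with $s$ the boundary arc length. Then $\Lambda-|D|$ is smoothing, and the $j$-th eigenvalues of $\Lambda$ and $|D|$ differ by $O(j^{-\infty})$. The traces $\operatorname{Tr}(\Lambda^m-|D|^m)$, $m\in\mathbb N$, are determined by the spectrum.

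## 2. Reparametrizing a boundary circle

In Sections 2–5 we fix $b$ and put
$$n_0=1\ \text{ if } b=1,\qquad n_0=0\ \text{ if } b\ge2 .$$
This is the lowest frequency that can occur in Neumann data. Circles carry the measure $d\theta/2\pi$ and the basis $e_k=z^k$. The operators $D^{-1}$ and $|D|^{-1}$ are taken to vanish on constants. The kernel of $|D|^{-1}$ is $-2\log|z-w|$.

For $0<r\le1$ and $F=\sum_{p,q\in\mathbb Z}F_{pq}z^pw^q$, set
$$\|F\|_r=\sup_{p,q}|F_{pq}|\,r^{-|p|-|q|}(1+|p|+|q|)^3 .$$
Let $F^-$ be the part of $F$ with $p,q\le0$. With an absolute constant $C$,
$$\|FG\|_r\le C\|F\|_r\|G\|_r,\qquad \|(FG)^--F^-G^-\|_r\le Cr^2\|F\|_r\|G\|_r. \tag{2.1}$$
The first bound holds because $(1+|p|+|q|)^{-3}$ dominates its own convolution square on $\mathbb Z^2$, up to a constant. For the second, note that $p'>0\ge p'+p''$ implies $|p'|+|p''|\ge|p'+p''|+2$. It follows from (2.1) that taking the part $F^-$ commutes with convergent power series in a small $F$, up to $O(r^2)$.

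The linear map $Q[h]=\dfrac{zh(z)-wh(w)}{z-w}$ satisfies $Q[1]=1$ and, for $n\geq1$,
$$Q[z^n]=\sum_{\substack{p+q=n\\p,q\ge0}}z^pw^q,\qquad Q[z^{-n}]=-\sum_{\substack{p+q=n\\p,q\ge1}}z^{-p}w^{-q}. \tag{2.2}$$
So $Q$ has norm one and commutes with $F\mapsto F^-$.

Consider sequences $v=(v_n)_{n>n_0}$ with the norm $\|v\|=\sup n^3|v_n|$. Let $\phi(x)=\log(1+x)$ if $n_0=1$, and $\phi(x)=x$ if $n_0=0$. For two such sequences $v,v^*$ of norm less than a small absolute constant $\varepsilon_0$, define
$$\psi(z)=\phi\Big(\sum r^nv_nz^{-n}\Big)-\phi\Big(\sum r^nv_n^*z^{n}\Big),\qquad f(z)=ze^{\psi(z)},$$
$$\kappa(z,w)=-2\log Q[e^\psi]+\psi(z)+\psi(w)=\sum_{k,l\in\mathbb Z}\kappa_{kl}z^kw^{-l}.$$
By (2.1) and (2.2), $\kappa$ is holomorphic in $(v,v^*)$ and $\|\kappa\|_r\le C$. It is symmetric in $z,w$, so $\kappa_{kl}=\kappa_{-l,-k}$.

Call the parameters *real* if $v^*=\bar v$. In that case, for small $r$, the map $f$ is a real-analytic diffeomorphism of $\mathbb T$, and it tends to the identity in $C^\infty$ as $r\to0$. Moreover
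$$\kappa(z,w)=-2\log\Big|\frac{f(z)-f(w)}{z-w}\Big| .$$
Let $U_f$ be the push-forward of densities by $f$, so that $U_f^*u=u\circ f$. Identifying $\kappa$ with its integral operator, we obtain
$$U_f^*|D|^{-1}U_f=|D|^{-1}+\kappa. \tag{2.3}$$

Define the Grunsky coefficients of $g(z)=z\exp\phi(\sum v_nz^{-n})$ by
$$-\log\frac{g(z)-g(w)}{z-w}=\sum_{k,l\ge1}B_{kl}(v)z^{-k}w^{-l}.$$
Each $B_{kl}$ is a polynomial whose monomials have index sum $k+l$. By (2.1) with $r=1$, its part of degree $d$ comes from a $d$-linear form of norm at most $C^d(k+l)^{-3}$. Expanding with (2.2) gives
$$B_{kk}=v_{2k}+\tfrac12\sum_{m+n=2k}\big(\min(m,n)-n_0\big)v_mv_n+(\text{degree}\ge3), \tag{2.4}$$
$$B_{k1}=v_{k+1},\qquad B_{22}=v_4+\tfrac12v_2^2\qquad\text{if }n_0=1. \tag{2.5}$$

**Lemma 1.** *For $k,l\ge1$, with absolute constants:*

(a) $\kappa_{-k,l}=r^{k+l}\big(2B_{kl}(v)+O(r^2(k+l)^{-3})\big)$.

(b) *If $n_0=0$, then* $\kappa_{-k,0}=r^k\big(v_k+O(r^2k^{-3})\big)$.

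(c) $\kappa_{kl}=\frac12\kappa_{k,-1}\kappa_{-1,l}+O(r^{k+l+4}k^{-3}l^{-3})=O(r^{k+l+2}k^{-3}l^{-3})$.

*Parts (a) and (b) also hold for $\kappa_{k,-l}$ and $\kappa_{k,0}$, with $v^*$ in place of $v$.*

*Proof.* In the norm $\|\cdot\|_r$,
$$\kappa^-=-2\log Q[e^{\psi^-}]+\psi^-(z)+\psi^-(w)+O(r^2).$$
Since $ze^{\psi^-(z)}=rg(z/r)$, this gives (a) and (b). Exchanging $v$ and $v^*$ replaces $\kappa(z,w)$ by $\kappa(1/z,1/w)$, which gives the last assertion.

For (c) we use that reparametrization preserves the form $\int u\,d\tilde u$; compare [NS]. For real parameters, $U_fDU_f^*=D$. On functions of mean zero, and modulo constants, we also have $U_f^*D^{-1}U_f=D^{-1}$. In the same sense, (2.3) therefore gives
$$(|D|^{-1}+\kappa)D(|D|^{-1}+\kappa)=D^{-1}.$$
The $(k,l)$ entry of this identity reads
$$2\kappa_{kl}=-\sum_{p\ne0}p\,\kappa_{kp}\kappa_{pl}\qquad(k,l\ge1).$$
By holomorphy it holds for all $(v,v^*)$. The $p$-th term is $O(|p|r^{k+l+2|p|}k^{-3}l^{-3})$, which proves the last bound in (c). Inserting that bound into the term $p=1$ proves the rest. ∎

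## 3. Long collars

A *core* is a Riemannian surface $X$ whose $b$ boundary circles are identified isometrically with $\mathbb T$ and have product neighborhoods. Every surface is conformal to a core, since a collar is conformally a flat cylinder. For $T=(T_1,\dots,T_b)$, let $X_T$ be $X$ with the cylinder $[0,T_j]\times\mathbb T$ attached to its $j$-th circle.

Let $H\subset L^2(\mathbb T)^b$ consist of the functions of total mean zero, and let $\Pi$ be the projection onto locally constant functions. On $H$ define
$$G=(\Lambda_X+|D|)^{-1},\qquad G_0=G-\tfrac12|D|^{-1},\qquad W=\Pi+2e^{-T|D|}(1-\Pi),$$
where $T$ acts as $T_j$ on the $j$-th circle.

**Lemma 2.** *As quadratic forms on $H$,*
$$\Lambda_{X_T}^{-1}=|D|^{-1}+T\Pi+WEW,\qquad E=\big(1-2G_0|D|e^{-2T|D|}\big)^{-1}G_0,$$
*whenever the last inverse exists.*

*Proof.* On the cylinders, a harmonic function has the form
$$u=c+tq+e^{t|D|}\alpha+e^{-t|D|}\beta,$$
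with $c,q$ locally constant and $\Pi\alpha=\Pi\beta=0$. Green's formula gives $q\in H$, and we normalize $c\in H$.

The condition $\Lambda_Xu=\partial_tu$ at $t=0$ says that $\eta:=c+\beta$ equals $G_0(q+2|D|\alpha)$. Let $h=\partial_tu|_{t=T}$. Then
$$q+2|D|\alpha=Wh+2|D|e^{-2T|D|}\eta,$$
so $\eta=EWh$. Finally, $u|_{t=T}=|D|^{-1}h+Tq+W\eta$. ∎

## 4. The eigenvalues

Fix $\Gamma\ge1$, and consider cores with $\|G\|\le\Gamma$. If $b=1$ this holds for every core. We will choose a small $\varepsilon>0$ and then a much smaller $r$. Unless stated otherwise, constants in this section depend only on $b,\Gamma,\varepsilon$.

**Lengths.** If $b=1$, put $L_1=1$ and take any $T\ge1/r$.

If $b\ge2$, put $L_j=\sqrt{p_j}$ with distinct primes $p_j$. Let
$$Z=\Big\{\xi\in\mathbb C^b:\sum_j\sqrt{L_j}\,\xi_j=0\Big\}.$$
Let $\lambda_\nu\ge1$ and $\xi^\nu$, for $1\le\nu<b$, be the eigenvalues and real orthonormal eigenvectors of the compression of $\operatorname{diag}(1,\dots,b)$ to $Z$. As $p_b\to\infty$, the space $Z$ tends to $\mathbb C^{b-1}\times\{0\}$. So we can fix the primes such that the $\lambda_\nu$ are distinct and the matrix
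$$J=\big((\xi^\nu_j)^2\big)_{\nu,j<b}$$
is invertible. Take
$$T_j=\frac1{L_j}\Big(\frac jr+\frac{\tau_j}{\varepsilon}\Big),\qquad |\tau_j|<1,\quad\tau_b=0.$$

**The operator.** Choose real parameters $v^{(j)}$ for each circle, giving $f_j$ and $\kappa^{(j)}$. Equip the conformal surface $X_T$ with the boundary length element for which $f_j:\mathbb T\to\partial_jX_T$ has constant speed $L_j$.

Put $U=\bigoplus\sqrt{L_j}\,U_{f_j}$. By (2.3) and Lemma 2, the reciprocals of the nonzero Steklov eigenvalues are the eigenvalues of
$$N=\bigoplus_jL_j\big(|D|^{-1}+T_j\Pi+\kappa^{(j)}\big)+U^*WEWU, \tag{4.1}$$
compressed to $\mathcal H=\{h:\sum\sqrt{L_j}\int h_j=0\}$.

Split $\mathcal H$ into *blocks* $a$, each with a frequency $|a|$ and a value $\mu_a$:

- For $k\ge1$, the block $a=(j,k)$ is spanned by $e_{\pm k}$ on the $j$-th circle. It has $|a|=k$ and $\mu_a=L_j/k$.
- If $b\ge2$, the block $a=\nu$ is spanned by $\xi^\nu$. It has $|a|=0$ and $\mu_a=\lambda_\nu/r$.

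Write $N=N_0+K$, where $N_0=\mu_a$ on block $a$. Put $w_a=r^{|a|}(1+|a|)^{-3}$.

We now allow complex $\tau$ and independent $v,v^*$. The operators $WU$ and $U^*W$ are then defined by their matrices, using the entries $\sqrt{L_j}\int f_j^{\mp p}z^{\pm l}$ for $U$ and $U^*$. Since $\|f_j^{\,p}\|_r\le(C/r)^{|p|}$, these entries are at most $C(C/r)^{|p|}r^{|l|}(1+|l|)^{-3}$. They vanish when $p=0\ne l$.

For $p\ne0$, the operator $W$ contributes a factor at most $2e^{-c|p|/r}$. Also $\|E\|\le2\Gamma+1$ for small $r$. Hence
$$\|(U^*WEWU)_{aa'}\|\le Cr^3w_aw_{a'}\qquad\text{if }|a|+|a'|>0. \tag{4.2}$$
The remaining entries are bounded independently of $\varepsilon$. So $K$ is holomorphic in the parameters, and
$$\|K_{aa'}\|+\|K_{a'a}\|\le Cw_ar^{|a'|}. \tag{4.3}$$

**Proposition 3.** *For small $r$, the operator $N$ is similar to $\bigoplus_a(\mu_a+M_a)$, where $M_a$ acts on block $a$, is holomorphic in the parameters, and is $O(r^{2|a|})$. For $a=(j,k)$, put $m_a=\frac12\operatorname{tr}M_a$ and $d_a=m_a^2-\det M_a$, so that the block has eigenvalues $\mu_a+m_a\pm\sqrt{d_a}$. With $v,v^*$ the parameters of the $j$-th circle,*
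$$d_a=4L_j^2r^{4k}\big(B_{kk}(v)B_{kk}(v^*)+O(rk^{-6})\big)\qquad(k\ge1), \tag{4.4}$$
$$m_a=-\gamma_ar^{2k+1+n_0}\big(v_{k+n_0}v^*_{k+n_0}+O(rk^{-6})\big)\qquad(k>n_0). \tag{4.5}$$
*Here $\gamma_a=2\frac{k+1}{k-1}$ if $b=1$, and $\gamma_a=L_j^2\sum_\nu(\xi_j^\nu)^2/\lambda_\nu>0$ if $b\ge2$. If $b\ge2$, then also*
$$|\varepsilon M_\nu-(J\tau)_\nu|\le C_0\varepsilon+Cr, \tag{4.6}$$
*with $C_0$ independent of $\varepsilon$.*

*Proof.* **Small divisors.** For $a\ne a'$ put $\delta_{aa'}=|\mu_a-\mu_{a'}|^{-1}$. If one of the frequencies is zero, then $\delta_{aa'}\le Cr$. Otherwise
$$\delta_{aa'}\le C\min(|a|,|a'|)^3.$$
To see this, let $a=(j,k)$ and $a'=(j',l)$ with $k\le l$. If $\mu_{a'}\le\mu_a/2$, the bound is clear. If not, then $l\le Ck$, and
$$|\mu_a-\mu_{a'}|=\frac{|L_j^2l^2-L_{j'}^2k^2|}{kl(L_jl+L_{j'}k)}\ge ck^{-3},$$
because the numerator is a nonzero integer. Thus in all cases
$$\delta_{aa'}r^{|a'|}\le Cr\,2^{-|a'|}. \tag{4.7}$$

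**Block diagonalization.** Fix $a$. Let $P$ be the projection onto its block, and put $R=(\mu_a-N_0)^{-1}(1-P)$. By (4.3), (4.7) and the symmetry of $\delta_{aa'}$,
$$\|R\|\le Cr^{1-|a|},\quad\|RK\|\le Cr,\quad\|RKP\|\le Crw_a,\quad\|PK\|\le Cr^{n_0}w_a.$$
We seek $Y=(1-P)YP$ such that $N(P+Y)=(P+Y)(\mu_a+M_a)$. This amounts to $M_a=PK(P+Y)$ together with the usual Riccati equation
$$Y=RK(P+Y)-RYPK(P+Y).$$
The right side maps the ball $\|Y\|\le1$ into itself, with Lipschitz constant $O(r)$. Its fixed point $Y_a$ is holomorphic in the parameters and satisfies
$$\|Y_a\|\le Crw_a,\qquad\|Y_a-RKP\|\le Cr^2w_a.$$
Since $\sum_a\|Y_a\|=O(r)$, the operator $1+\sum_aY_a$ is invertible. It gives the required similarity.

We have $M_a=K_{aa}+O(rw_a^2)$, which yields the bound on $M_a$ and (4.6). For $|a|\ge1$ we need the finer expansion
$$M_a=K_{aa}+\sum_{\substack{|a'|=n_0\\a'\ne a}}\frac{K_{aa'}K_{a'a}}{\mu_a-\mu_{a'}}+O(r^{2+n_0}w_a^2). \tag{4.8}$$
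Indeed, $PK(Y_a-RKP)$ is within the stated error. So are the terms of $PKRKP$ with $|a'|>n_0$, whose sum is at most $Cw_a^2\sum_{l>n_0}l^3r^{2l}$. The sum displayed in (4.8) is $O(r^{1+n_0}w_a^2)$.

**The splitting.** By (4.2) and Lemma 1, the diagonal entries of $M=M_a$ are $O(rw_a^2)$. Its off-diagonal entries are $2L_jr^{2k}(B_{kk}+O(rk^{-3}))$, with $B_{kk}$ evaluated at $v$ and $v^*$ respectively. Since $d_a=\frac14(M_{11}-M_{22})^2+M_{12}M_{21}$, we obtain (4.4).

**The midpoint.** If $b=1$ and $k\ge2$, then (4.8) and Lemma 1(c) show that both diagonal entries are
$$\Big(\frac12+\frac1{1/k-1}\Big)\kappa_{k,-1}\kappa_{-1,k}+O(r^3w_a^2).$$
Now Lemma 1(a) and (2.5) give (4.5). If $b\ge2$, both diagonal entries are
$$L_j^2\kappa_{k,0}\kappa_{0,k}\sum_\nu\frac{(\xi_j^\nu)^2}{L_j/k-\lambda_\nu/r}+O(r^2w_a^2),$$
and Lemma 1(b) gives (4.5). Here $\gamma_a>0$ because no coordinate vector is orthogonal to $Z$. ∎

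## 5. Prescribing the spectrum

We now choose $v$ so that $B_{kk}$ is essentially a sum of two terms of equal size. Their relative phase then controls $|B_{kk}|$.

Call an index $n>n_0$ *free* if it is odd, or if $n_0=1$ and $n=2$. The other indices are $2k$ with $k>n_0$. Let $n_1=2n_0+1$ be the first odd index. To each $k>n_0$ attach two free indices
$$(k',k'')=(n_1,\,2k-n_1)\ \text{ if }k\ge n_1,\qquad (k',k'')=(2,2)\ \text{ if }n_0=1,\ k=2.$$
By (2.4), the coefficient $c_k$ of $v_{k'}v_{k''}$ in $B_{kk}$ lies in $\{\frac12,1,2\}$. Set
$$\rho_{n_1}=\varepsilon,\qquad\rho_n=\varepsilon^2n^{-3}\ \text{ for the other free }n,\qquad\rho_{2k}=c_k\rho_{k'}\rho_{k''}.$$

Fix phases $\omega_n\in\mathbb T$ for the free indices. On each circle take unknowns $x=(x_n)_{n>n_0}$ and $y=(y_k)_{k>n_0}$, and put
$$v_n=\rho_n\omega_ne^{x_n}\quad(n\text{ free}),\qquad v_{2k}=i\rho_{2k}\,\omega_{k'}\omega_{k''}\,e^{x_{2k}+iy_k}. \tag{5.1}$$
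Define $v^*$ by the same formulas, with $-i$ in place of $i$ and $1/\omega_n$ in place of $\omega_n$.

Let $\mathbf x\in\ell^\infty$ be the list of all the $x$'s and $y$'s, together with $\tau_1,\dots,\tau_{b-1}$. Real $\mathbf x$ give real parameters. On the complex unit ball we have $\|v\|,\|v^*\|=O(\varepsilon)$.

**Proposition 4.** *There is $\delta>0$ such that the following holds if $\varepsilon$, and then $r$, is small enough in terms of $b$ and $\Gamma$. Take any core with $\|G\|\le\Gamma$, any phases $\omega$, and, if $b=1$, any $T\ge1/r$. Then there is exactly one real $\mathbf x$ with $\|\mathbf x\|_\infty\le\delta$ such that*
$$m_{(j,k)}=-\gamma_{(j,k)}r^{2k+1+n_0}\rho_{k+n_0}^2,\qquad d_{(j,k)}=8L_j^2r^{4k}\rho_{2k}^2\qquad(k>n_0),$$
$$d_{(1,1)}=4r^4\rho_2^2\ \text{ if }b=1,\qquad M_\nu=0\ \text{ for all }\nu\ \text{ if }b\ge2.$$
*It depends real-analytically on any finitely many $\omega_n$.*

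*Proof.* We first claim that, with an absolute constant,
$$B_{kk}(v)=v_{2k}+c_kv_{k'}v_{k''}+O(\varepsilon\rho_{2k})\qquad(k>n_0). \tag{5.2}$$
For $n_0=1$ and $k=2$ this is (2.5). For $k\ge n_1$ we have $\rho_{2k}\ge c\,\varepsilon^3k^{-3}$. Deleting the entry $v_{n_1}$ from $v$ leaves a sequence of norm $O(\varepsilon^2)$. So, up to $O(\varepsilon^4k^{-3})$, the only possible contributions to $B_{kk}$ are the linear term, the quadratic term containing $v_{n_1}$, and $v_{n_1}^3$. The last does not occur, because its index sum is odd. This proves (5.2), and the same holds for $v^*$.

Define $\Phi(\mathbf x)$ and $\Phi^0(\mathbf x)$ by the following lists of coordinates. In each row, $x$ and $y$ belong to the circle in question.

| Coordinate of $\Phi$ | Coordinate of $\Phi^0$ | Range |
|---|---|---|
| $-m_{(j,k)}/(\gamma_{(j,k)}r^{2k+1+n_0}\rho_{k+n_0}^2)$ | $e^{2x_{k+n_0}}$ | $k>n_0$ |
| $d_{(1,1)}/(4r^4\rho_2^2)$ | $e^{2x_2}$ | $b=1$ |
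| $d_{(j,k)}/(4L_j^2r^{4k}\rho_{2k}^2)$ | $e^{2x_{2k}}+e^{2x_{k'}+2x_{k''}}-2e^{x_{2k}+x_{k'}+x_{k''}}\sin y_k$ | $k>n_0$ |
| $\varepsilon M_\nu$ | $(J\tau)_\nu$ | $b\ge2$ |

The equations to be solved are $\Phi(\mathbf x)=\Phi^0(0)$.

We have $\rho_n\ge c\,\varepsilon^4n^{-3}$ for all $n$. So Proposition 3, (5.2), and the identity $B_{11}=v_2$ for $b=1$ give
$$\sup_{\|\mathbf x\|_\infty<1}\|\Phi(\mathbf x)-\Phi^0(\mathbf x)\|_\infty\le C_0\varepsilon+C_\varepsilon r,$$
where $C_0$ is independent of $\varepsilon$. This bound is uniform in the core, $T$ and $\omega$. Both maps are bounded and have holomorphic coordinates, so they are holomorphic into $\ell^\infty$. By Cauchy's estimate, their derivatives differ by at most twice this bound on the ball of radius $\frac12$.

The map $\Phi^0$ does not depend on $\varepsilon$, $r$, $\omega$ or the core. Its derivative $\mathsf A$ at $0$ has a bounded inverse: the first two rows determine every $x_n$, the third then determines every $y_k$, and the fourth determines $\tau$.

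Choose $\delta<\frac12$ so that $\|1-\mathsf A^{-1}d\Phi^0\|\le\frac14$ on the closed ball of radius $\delta$. Once $C_0\varepsilon+C_\varepsilon r$ is small, the map
$$\mathbf x\mapsto\mathbf x-\mathsf A^{-1}\big(\Phi(\mathbf x)-\Phi^0(0)\big)$$
is a contraction of that ball into itself. It preserves real points, because there $N$ is self-adjoint and so each $M_a$ has real eigenvalues. This proves existence and uniqueness.

All the estimates persist for complex $\omega_n$ with $\frac12<|\omega_n|<2$. Hence the fixed point is holomorphic in these variables. ∎

For $b\ge2$, Proposition 4 prescribes the entire spectrum, independently of the core.

For $b=1$, the bound $M_{(1,k)}=O(r^{2k})$ shows that the eigenvalues of the $k$-th block are $1/\sigma_{2k-1}$ and $1/\sigma_{2k}$. So we have prescribed
$$\sigma_1^{-1}-\sigma_2^{-1}\quad\text{and}\quad\sigma_3,\sigma_4,\sigma_5,\dots \tag{5.3}$$
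The one remaining number is fixed by the determinant.

## 6. The determinant

In this section $b=1$ and the boundary has length $2\pi$. Put
$$\Delta=\prod_{k\ge1}\frac{\sigma_{2k-1}\sigma_{2k}}{k^2}.$$
The numbers (5.3) and $\Delta$ determine $\sigma_1\sigma_2$, and hence the whole spectrum.

The next lemma is the conformal invariance theorem of Guillarmou and Guillopé [GG]. We include a short proof that makes no use of orientability.

**Lemma 5.** *$\Delta$ depends only on the conformal class. In particular, $\Delta=1$ for every disk.*

*Proof.* Join two length elements by a smooth path $ds_t=e^{\varphi_t}ds$ of total length $2\pi$. In arc length coordinates, $\Lambda_t=|D|+R_t$, with $R_t$ in a bounded set of smoothing operators. For large $k$, let $P_k$ and $P_k^0$ be the projections onto the first $2k+1$ eigenfunctions of $\Lambda_t$ and $|D|$.

The operator $Y=(1-P_k^0)P_k$ satisfies
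$$|D|Y=Y\Lambda_t-(1-P_k^0)R_tP_k.$$
Hence $(k+1)\|Y\|\le(k+\frac12)\|Y\|+O(k^{-\infty})$. The two projections have equal rank, so $\|P_k-P_k^0\|=\|Y\|=O(k^{-\infty})$.

Since $\int\dot\varphi_t\,ds_t=0$, first-order perturbation theory gives, uniformly in $t$,
$$\frac d{dt}\sum_{j=1}^{2k}\log\sigma_j=-\operatorname{Tr}(\dot\varphi_tP_k)=-\operatorname{Tr}(\dot\varphi_tP_k^0)+O(k^{-\infty})=O(k^{-\infty}).$$
Integrate in $t$ and let $k\to\infty$. ∎

For a core $X$, put
$$s(X)=1-2\langle Ge_1,e_1\rangle.$$

**Lemma 6.** *The function $T\mapsto\Delta(X_T)$ is continuous on $[0,\infty)$, and:*

(a) $\log\Delta(X_T)=4s(X)e^{-2T}+O(e^{-4T})$ *for $T\ge1$, with an absolute constant.*

(b) $\Delta(X_T)$ *is nonincreasing in $T$.*

(c) $s(X)>0$ *unless $X$ is a disk.*

*Proof.* (a) Write $\Lambda_T=\Lambda_{X_T}$ and $A_T=|D|^{-1/2}\Lambda_T|D|^{-1/2}$ on $H$. The operator
$$S=2|D|^{1/2}G_0|D|^{1/2}=2(1+A_0)^{-1}-1$$
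is self-adjoint and smoothing. It satisfies $\|S\|<1$ and $S_{11}=S_{-1,-1}=-s(X)$. With $S_T=e^{-T|D|}Se^{-T|D|}$, Lemma 2 becomes
$$A_T=(1-S_T)(1+S_T)^{-1}.$$
Thus $\Lambda_T-|D|$ is smooth in $T$ in trace norm, and tends to $0$ in that norm as $T\to\infty$. Therefore $\Delta(X_T)\to1$, and
$$\frac d{dT}\log\Delta(X_T)=\operatorname{Tr}(\Lambda_T^{-1}\dot\Lambda_T)=4\operatorname{Tr}\big(|D|S_T(1-S_T^2)^{-1}\big). \tag{6.1}$$
For $T\ge1$ this equals $-8s(X)e^{-2T}+O(e^{-4T})$. Integrating from $T$ to $\infty$ proves (a).

(b) We have $A_T-A_T^{-1}=-4S_T(1-S_T^2)^{-1}$. So (6.1) equals $-\operatorname{Tr}\mathcal R$, where
$$\mathcal R=\Lambda_T-D\Lambda_T^{-1}D$$
is smoothing. It suffices to show that its kernel is nonnegative on the diagonal.

Let $u$ be a smooth real function on the boundary with exactly two critical points, and let $h=\Lambda_T^{-1}u'$. Extend both harmonically, and write $\mathcal E$ for the Dirichlet energy. Each $c\in(\min u,\max u)$ is attained at exactly two boundary points: $x_+(c)$, where $u$ increases, and $x_-(c)$, where it decreases. For almost every $c$, the level set $\{u=c\}$ is a compact one-manifold, so it contains an arc joining these two points. By the coarea formula,
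$$\mathcal E(h)=\int_{\partial X_T}h\,du=\int\big(h(x_+(c))-h(x_-(c))\big)\,dc\le\int_{X_T}|\nabla h||\nabla u|\le\sqrt{\mathcal E(h)\mathcal E(u)}.$$
Hence $2\pi\langle\mathcal Ru,u\rangle=\mathcal E(u)-\mathcal E(h)\ge0$. Taking for $u$ Poisson kernels that concentrate at a point $x$ gives $\mathcal R(x,x)\ge0$.

(c) This is a variant of the classical area theorem. Write $s=s(X)$, and let $X_\infty$ be $X$ with a half-infinite cylinder attached. The proof of Lemma 2, with $\alpha=e_1$, gives a harmonic map $F:X_\infty\to\mathbb C$ that equals
$$e^{t+i\theta}+\sum_{k\ne0}\beta_ke^{-|k|t+ik\theta},\qquad\beta_1=-s,$$
on the cylinder. For large $T$, the image $F(\partial X_T)$ is a Jordan curve bounding a domain $O_T$. Green's formula gives
$$\tfrac12\int_{X_T}|\nabla F|^2=\pi e^{2T}+o(1),\qquad\operatorname{Area}(O_T)=\pi e^{2T}-2\pi s+o(1).$$
Let $n_T(\zeta)$ be the number of preimages of $\zeta$ in $X_T$. By degree theory mod $2$, we have $n_T\ge1$ on $O_T$. The area formula yields
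$$2\pi s+o(1)=\int_{X_T}\Big(\tfrac12|\nabla F|^2-|\operatorname{Jac}F|\Big)+\int_{\mathbb C}(n_T-\mathbf 1_{O_T}).$$
Both integrands are nonnegative, so $s\ge0$.

Suppose $s=0$. By Fatou's lemma, $F$ is weakly conformal and almost every point has exactly one preimage. A nonconstant weakly conformal harmonic map to $\mathbb C$ is locally holomorphic or antiholomorphic, hence open. An open map that takes some value twice takes an open set of values twice, so $F$ is injective. It is also surjective, since the $O_T$ exhaust $\mathbb C$. Thus $X_\infty$ is homeomorphic to $\mathbb C$, and $X$ is a disk. ∎

## 7. Proofs of Theorems A, B and C(2)

### Proof of Theorem A

Take $b=1$, and let the core be a rotationally symmetric disk. Then $E=0$, and $X_T$ is conformally $\overline{\mathbb D}$ with its usual boundary coordinate. Fix $\omega_2=1$ and $\omega_3=e^{i\pi/4}$, and let $\omega=(\omega_5,\omega_7,\dots)$ range over $\mathbb T^{\mathbb N}$.

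Proposition 4 gives $\mathbf x(\omega)$, $v(\omega)$ and $f_\omega$. By (5.3) and Lemma 5, the resulting spectrum does not depend on $\omega$.

*Realization in the plane.* As usual, let $F_\omega$ be holomorphic on $\overline{\mathbb D}$ with nonvanishing derivative, $F_\omega(0)=0$, $F_\omega'(0)>0$, and
$$|F_\omega'|=|(f_\omega^{-1})'|\quad\text{on }\mathbb T.$$
It extends holomorphically across $\mathbb T$, because $f_\omega$ is real-analytic. As $r\to0$, we have $F_\omega\to\mathrm{id}$ in $C^\infty$, uniformly in $\omega$. So for small $r$ it is an embedding with strictly convex image. The curve $F_\omega\circ f_\omega$ has unit speed, so $F_\omega(\mathbb D)$ has the spectrum just constructed.

*Dependence on $\omega$.* Analyticity follows from Proposition 4, since inverting $f_\omega$ and taking harmonic extensions preserve joint real-analyticity.

For continuity, let $\omega^{(m)}\to\omega$ coordinatewise. Every subsequence of $\mathbf x(\omega^{(m)})$ has a further subsequence converging coordinatewise to some $\mathbf x$ in the closed $\delta$-ball. Along it the maps $f$ converge in $C^\infty$, so every eigenvalue converges. Hence $\mathbf x$ solves the equations of Proposition 4 for $\omega$, and $\mathbf x=\mathbf x(\omega)$ by uniqueness. Thus $F_{\omega^{(m)}}\to F_\omega$ in $C^\infty$.

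*Noncongruence.* By Lemma 1(a) and (2.5), the holomorphic map
$$(v,v^*)\mapsto\big(\tfrac12r^{-n}\kappa_{1-n,1}\big)_{n\ge2}$$
equals $v+O(r^2)$ in the norm $\|\cdot\|$. By Cauchy's estimate, for small $r$ it is injective on real parameters with $\|v\|<\varepsilon_0/2$. So the operator $N=|D|^{-1}+\kappa$ on $H$ determines $v$.

A congruence between two of our domains acts on the arc length parameter by $z\mapsto\lambda z$ or $z\mapsto\lambda\bar z$, with $|\lambda|=1$, and intertwines the operators $N$. Replacing $v_n$ by $\lambda^{-n}v_n$ changes $\kappa(z,w)$ to $\kappa(\lambda z,\lambda w)$. Replacing $v$ by $\bar v$ changes it to $\kappa(\bar z,\bar w)$. So the parameters $v,\tilde v$ of congruent domains satisfy, for some $\lambda\in\mathbb T$,
$$\tilde v_n=\lambda^nv_n\ \text{ for all }n,\qquad\text{or}\qquad\tilde v_n=\lambda^n\bar v_n\ \text{ for all }n.$$

For free $n$, the phase of $v_n$ is $\omega_n$. In the second case, the indices $n=2,3$ give $\lambda^2=1$ and $\lambda^3=i$, which is impossible. In the first case they give $\lambda=1$, so $\tilde\omega=\omega$. ∎

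### Proof of Theorem B

*Part 2.* By [GPPS], the surface has one boundary component, of the same length as that of the disk. Rescale so that this length is $2\pi$. Then $\Delta=1$. Let $X$ be a core in the conformal class of the surface. If $X$ were not a disk, Lemmas 5 and 6 would give $\Delta=\Delta(X)\ge\Delta(X_T)>1$ for large $T$.

*Part 1.* Fix a core $X^0$, a conformal disk $\{|z|\le1\}$ in its interior, and $t_0>0$. A *modification* of $X^0$ is a core $X$ obtained by replacing $\{|z|\le e^{-t_0}\}$ by any Riemannian surface with one boundary circle, glued in smoothly. Every connected sum of $X^0$ with a closed surface arises in this way.

A function on $\{e^{-t_0}\le|z|\le1\}$ with values $\sum u_kz^k$ on $|z|=1$ has energy at least
$$2\pi\sum_k|k|\tanh(|k|t_0)\,|u_k|^2.$$
This is at least $\tanh t_0$ times the energy of the harmonic extension of those values to the disk. Therefore $\Lambda_X\ge(\tanh t_0)\Lambda_{X^0}$, and every modification satisfies
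$$G_X\le(\coth t_0)\,G_{X^0}. \tag{7.1}$$

Suppose $b\ge2$. Take for $X^0$ a sphere with $b$ holes. Its modifications realize all surfaces with $b$ boundary components, and by (7.1) one value of $\Gamma$ serves for all of them. Proposition 4 gives each of these surfaces a conformal class and a length element with one and the same spectrum. Take the flat representatives.

Suppose $b=1$. Use two cores $X^0$: a one-holed torus and a Möbius band. Their modifications realize all surfaces with connected boundary except the disk. By Lemma 6(c) and (7.1), if $t_0$ is large then all these modifications satisfy $s(X)\ge s_0$ for one constant $s_0>0$.

By Lemma 6(a), there is a single $T_*\ge1/r$ such that every modification satisfies
$$\log\Delta(X_{T_*})\ge\eta:=s_0e^{-2T_*}.$$
Since $\log\Delta(X_T)\to0$, for each $X$ there is $T\ge T_*$ with $\log\Delta(X_T)=\eta$. Apply Proposition 4 with this $T$. The resulting surfaces share the numbers (5.3). By Lemma 5 they also share $\Delta=e^\eta$. So they are isospectral. ∎

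### Proof of Theorem C(2)

The surface $\Sigma$ is the connected sum of one of the cores $X^0$ above with a closed surface other than the sphere. Choose modifications in which the connecting neck contains a flat cylinder of circumference $1$ and height $n$. The preceding proof gives isospectral flat metrics $g_n$ on $\Sigma$ that contain these cylinders conformally.

The circles of the neck are noncontractible, since they bound no disk. Let $\operatorname{sys}(g)$ be the infimum of the lengths of noncontractible loops. Cauchy–Schwarz on each circle gives
$$\operatorname{Area}(g_n)\ge n\operatorname{sys}(g_n)^2.$$
But $\operatorname{Area}/\operatorname{sys}^2$ is invariant under diffeomorphisms, and it stays bounded along any sequence converging in $C^0$ to a metric. ∎

## 8. Compactness in genus zero

The first step holds in every genus. It sharpens the convexity argument of [JS1] and [JW2, §3]. In this section inner products are taken with respect to arc length, and "bounded" means bounded in terms of the spectrum alone.

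**Lemma 7.** *On an orientable surface, the kernel of $R=\Lambda-|D|$ is bounded in every $C^m$ norm, in arc length coordinates.*

*Proof.* Let $e_\alpha$ be the orthonormal basis of exponentials on the boundary circles, with $|D|e_\alpha=\mu_\alpha e_\alpha$. By Stokes' theorem,
$$|\langle Du,u\rangle|=\Big|\int d\bar u\wedge du\Big|\le\langle\Lambda u,u\rangle.$$
Hence $\langle\Lambda e_\alpha,e_\alpha\rangle\ge\mu_\alpha$. For $x,\mu\ge0$ and integers $m\ge2$,
$$x^m-\mu^m\ge m\mu^{m-1}(x-\mu)+\mu^{m-2}(x-\mu)^2.$$
Take $\mu=\mu_\alpha$, integrate against the spectral measure of $\Lambda$ at $e_\alpha$, and sum over $\alpha$. This gives
$$\sum_\alpha\mu_\alpha^{m-2}\|Re_\alpha\|^2\le\operatorname{Tr}(\Lambda^m-|D|^m).$$
The right side and the boundary lengths are spectral invariants. Since $R$ is self-adjoint, its matrix entries decay rapidly in both indices, with bounded constants. ∎

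### Proof of Theorem C(1)

By Koebe's theorem, each surface in the family is conformally $\widehat{\mathbb C}\setminus\bigcup_{j=1}^bV_j$, where the $V_j$ are round open disks with disjoint closures. Let $\chi_j$ be a Möbius map of $\widehat{\mathbb C}\setminus V_j$ onto $\overline{\mathbb D}$. Let $f_j=e^{i\varphi_j}$ be the composition of $\chi_j$ with the parametrization of $\partial V_j$ by the arc length of the given metric. We can choose $\chi_j$ so that $\varphi_j(0)=\varphi_j''(0)=0$ and $\varphi_j'(0)=1$.

**Step 1: each $\log\varphi_j'$ is bounded in $C^\infty$.** Following [JW2], we fill in holes. Take a function $u$ on $\partial V_j$, extended by zero to the other circles. Let $\mathcal E_j(u)$, $\mathcal E_{jk}(u)$ and $\mathcal E(u)$ be the energies of its harmonic extensions to $\widehat{\mathbb C}\setminus V_j$, to $\widehat{\mathbb C}\setminus(V_j\cup V_k)$, and to the surface. The Dirichlet principle gives
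$$\mathcal E_j\le\mathcal E_{jk}\le\mathcal E.$$

Since $\mathcal E_j(e_\alpha)\ge\mu_\alpha$, the nonnegative form $\mathcal E-\mathcal E_j$ has diagonal entries at most $\langle Re_\alpha,e_\alpha\rangle$. By Cauchy–Schwarz and Lemma 7, its kernel is bounded in $C^\infty$. The same then holds for $\Lambda_j-|D|$, where $\Lambda_j$ is the operator of $\mathcal E_j$.

Off the diagonal, $-\pi$ times the kernel of $\Lambda_j$ is
$$\frac{f_j'(x)f_j'(y)}{(f_j(x)-f_j(y))^2}=\frac1{(x-y)^2}+\frac16\mathcal S_j(x)+O(x-y),$$
where $\mathcal S_j$ is the Schwarzian derivative of $f_j$. So $\mathcal S_j$ is bounded in $C^\infty$.

The function $h=(\varphi_j')^{-1/2}e^{-i\varphi_j/2}$ solves $h''+\frac12\mathcal S_jh=0$ with fixed initial data. Hence it is bounded in $C^\infty$ over a period. Also $|\operatorname{Im}(\bar hh')|=\frac12$, so $|h|$ is bounded below. Since $\varphi_j'=|h|^{-2}$, Step 1 follows.

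**Step 2: pairs of circles.** The disk $\chi_j(V_k)$ is the image of $\{|z|<e^{-l_{jk}}\}$ under an automorphism $g_{jk}$ of $\mathbb D$. Here $l_{jk}=l_{kj}$ is the conformal height of the annulus between the two circles. Put $z_{jk}=g_{jk}(0)$.

Let $u(z_{jk})$ denote the value of the harmonic extension of $u$ to $\mathbb D$. Separation of variables in the annulus, together with Step 1, gives
$$\frac{2\pi}{l_{jk}}|u(z_{jk})|^2\le\mathcal E_{jk}(u)-\mathcal E_j(u)\le\mathcal E(u)-\mathcal E_j(u)\le C\|u\|_{L^1}^2.$$
Letting $u$ tend to a point mass bounds the Poisson kernel at $z_{jk}$:
$$\frac{1+|z_{jk}|}{1-|z_{jk}|}\le C\sqrt{l_{jk}}. \tag{8.1}$$
In particular, $l_{jk}\ge c>0$.

**Step 3: the normalizations are compatible.** Join $j$ and $k$ by an edge if $l_{jk}\le l_*$. We claim that this graph is connected when $l_*$ is large in terms of the spectrum.

Suppose that no edge leaves a nonempty proper set $I$ of indices. Let $u_{jk}$ equal $0$ on $V_j$ and $1$ on $V_k$, and be harmonic in between. The function
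$$\min_{j\in I}\max_{k\notin I}u_{jk}$$
equals $0$ on the circles in $I$ and $1$ on the others. Its energy is at most $2\pi b^2/l_*$. Hence $\sigma_1\le C/l_*$, which is false for large $l_*$.

For an edge $jk$, (8.1) confines $g_{jk}$ and $g_{kj}$ to a compact set. The Möbius map $g_{kj}^{-1}\chi_k\chi_j^{-1}g_{jk}$ exchanges $\{|z|>1\}$ and $\{|z|<e^{-l_{jk}}\}$. So it has the form $z\mapsto\lambda e^{-l_{jk}}/z$ with $|\lambda|=1$, and it also lies in a compact set. By connectedness, all the maps $\chi_k\chi_1^{-1}$ lie in a compact set of Möbius maps.

**Step 4: conclusion.** Normalize so that $\chi_1$ is the identity. Along a subsequence of any sequence in the family, every $\chi_j$ converges, and every $f_j$ converges in $C^\infty$ to a diffeomorphism. Thus the $V_j$ converge to round disks, whose closures are disjoint because $l_{jk}\ge c$. The boundary length elements converge in $C^\infty$ to positive limits.

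The flat metrics have the form $e^{2u}|dz|^2$, where $u$ is harmonic with boundary values given by these length elements. Identify the circle domains with their limit by diffeomorphisms tending smoothly to the identity. Elliptic regularity then shows that the metrics converge in $C^\infty$. ∎
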